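\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defini}[theo]{Definition}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\QM}{{\mathbb Q}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\TM}{{\mathbb T}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\title{Exotic invariant manifolds of hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which closed topological manifolds occur as invariant sets of
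hyperbolic automorphisms of tori, a question going back to Smale and Hirsch.
We show that such manifolds need not be aspherical, that in every dimension
$d\ge 6$ one of them is not homotopy equivalent to any closed smooth or
piecewise linear manifold, and that they span the rational oriented bordism
group in every dimension $4m\ge 8$. The examples carry mixing dynamics, and
their Hausdorff dimension can be taken arbitrarily close to their topological
dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

A hyperbolic automorphism of a torus is given by an integer matrix, but its
compact invariant sets can be very complicated. Smale asked whether such a set
can be a closed topological manifold other than a finite union of translated
subtori, and Hirsch \cite{Hi70} began the study of the restrictions which
invariance puts on the topology of a manifold. With some regularity the
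situation is rigid: the work of Franks \cite{Fr77}, Ma\~n\'e \cite{Ma79} and
Zeghib \cite{Ze95} on smooth, rectifiable and Lipschitz invariant objects
always leads back to subtori. For general hyperbolic sets there is more
freedom. Franks and Robinson \cite{FR76} realized $\TM^3\#\TM^3$ as a
hyperbolic set, but their ambient diffeomorphism is not Anosov.

Without regularity, published work has concentrated on surfaces. Fathi
\cite{Fa88} used the semiconjugacy of Franks \cite{Fr70} to map pseudo-Anosov
homeomorphisms into toral automorphisms. Band \cite{Ba03} found a class for
which this map is not injective, and Barge and Kwapisz \cite{BK10} obtained
almost everywhere injectivity; see also \cite{Bo10}. As far as we know, all the
invariant manifolds recorded in the literature are unions of tori.

We are concerned here with higher dimensions. There, even if one admits
surfaces of higher genus, a large part of the expected rigidity could survive.
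Products of tori and orientable surfaces are aspherical, they are smoothable,
and their Pontryagin classes vanish. One may therefore ask whether the ambient
linear dynamics forces any of these three properties. We show that it forces
none of them.

Our manifolds are fibres of a map from a product of surfaces to a two-torus,
obtained by adding up branched coverings. Regular fibres of such maps were
introduced by Dimca, Papadima and Suciu \cite{DPS09} in the study of K\"ahler
groups, see also \cite{LI19}, and we follow their argument to see that they are
not aspherical. For the other two properties we use a singular fibre. The
coverings are chosen so that its singularities are those of Brieskorn
\cite{Br66}. These are invisible in the local topology, at least after taking a
product with a torus, but they contribute to the signature. That varieties with
such singularities can be non-smoothable manifolds is an idea of Kuiper
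\cite{Ku67}, and the way we use Rokhlin's theorem on a product with a torus
comes from the work of Kirby and Siebenmann \cite{KS77}.

The dynamical ingredient is a family of totally ramified coverings, one of each
odd degree $k\ge3$, to which one and the same automorphism of the two-torus
lifts, and each of which embeds in a hyperbolic toral automorphism. The lifts
are products of twists as in Thurston's construction \cite{Th88}, and the
embeddings are instances of Franks' semiconjugacy. We prove all that we need
about them.

\paragraph{Summary of results}
We call a closed topological manifold {\em invariant} if it is homeomorphic to
a subset $X$ of a torus with $L(X)=X$ for some hyperbolic automorphism $L$.
Section~\ref{sec-prelim} collects the classical theorems we use, and
Section~\ref{sec-cover} constructs the coverings. In Section~\ref{sec-fibres}
we turn to the fibres of the sum map. The regular fibre gives:

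\medskip
\noindent {\bf Theorem} (Theorem~\ref{thm-asph} in the main text.) {\em
For $d=4$ and for every $d\ge 6$ there is a connected invariant $d$-manifold
which is not aspherical. Its fundamental group is not that of any finite
aspherical complex.}
\medskip

The singular fibre with exponents $3,5,13$ is a four-dimensional homology
manifold of signature $504$. It leads to our main result.

\medskip
\noindent {\bf Theorem} (Theorem~\ref{thm-PL} in the main text.) {\em
For every $d\ge 6$ there is a connected invariant $d$-manifold which is not
homotopy equivalent to any closed piecewise linear manifold. In particular it
has no smooth structure.}
\medskip

Products of singular fibres then show that invariance imposes no linear
relation on Pontryagin numbers in dimensions greater than four.

\medskip
\noindent {\bf Theorem} (Theorem~\ref{thm-bord} in the main text.) {\em
For every $m\ge2$, the rational bordism group of oriented topological
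$4m$-manifolds has a basis consisting of connected invariant manifolds.}
\medskip

In all three theorems the automorphism is topologically mixing on the invariant
set, and the Hausdorff dimension of this set can be made to exceed its
topological dimension by as little as we please (Proposition~\ref{prop-reg}).
We do not obtain a classification of invariant manifolds. We also leave open
whether a five-dimensional one can fail to be aspherical, whether one of
dimension four or five can fail to be smoothable, and whether a
four-dimensional one can have non-zero signature.

\section{Preliminaries for invariant manifolds}
\label{sec-prelim}

\subsection{Toral systems}

A torus is the quotient of a finite-dimensional real vector space by a lattice.
An automorphism is {\em hyperbolic} if its linear lift has no eigenvalue of
modulus one. Equivalently, no non-zero vector has a bounded two-sided orbit.

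\begin{defini}
Let $f$ be a homeomorphism of a compact metric space $X$. We call $(X,f)$
{\em toral} if there are a hyperbolic automorphism $L$ of a torus $T$ and a
continuous injection $h:X\to T$ with $h\circ f=L\circ h$.
\end{defini}

A closed manifold is thus invariant if and only if it carries a toral system.
Finite products of toral systems are toral, and so is the restriction to a
closed subset $X'$ with $f(X')=X'$. Every torus $\TM^j$ with $j\ge2$ is
invariant, as one sees from block sums of the companion matrices of $x^2-x-1$
and $x^3-x-1$.

\subsection{Brieskorn singularities}

Let $n\ge2$, let $\kk=(k_0,\dots,k_n)$ be integers with $k_i\ge2$, and let
$g(z)=z_0^{k_0}+\dots+z_n^{k_n}$. The {\em link} $\Sigma(\kk)$ is the
intersection of $g^{-1}(0)$ with the boundary of a small ball around $0$. The
{\em Milnor fibre} $\Phi(\kk)$ is the intersection of the ball with a nearby
regular level set, with its complex orientation.

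\begin{theo}[\cite{Br66,Mi68}]
\label{thm-Br}
\begin{enumerate}[(i)]
\item The part of $g^{-1}(0)$ in the ball is homeomorphic to the cone over
$\Sigma(\kk)$, which is a connected closed $(2n-1)$-manifold. The Milnor fibre
has the homotopy type of a wedge of $n$-spheres. Their number, the Milnor
number, is $\prod_i(k_i-1)$.
\item If the $k_i$ are pairwise coprime, then $\Sigma(\kk)$ is an integral
homology sphere. If moreover $n\ge3$, it is homeomorphic to a sphere.
\item If $n$ is even, the signature of $\Phi(\kk)$ is
\begin{equation}
\label{eq-sigma}
\sigma(\kk)=\sum_{0<j_i<k_i}
\sgn\sin\pi\Bigl(\frac{j_0}{k_0}+\dots+\frac{j_n}{k_n}\Bigr).
\end{equation}
\end{enumerate}
\end{theo}

\begin{lemma}
\label{lem-nonzero}
If $n$ is even and all the $k_i$ are large enough, then $\sigma(\kk)\ne0$.
\end{lemma}
\begin{proof}
As $\min_i k_i\to\infty$, the Riemann sums $\sigma(\kk)/\prod_ik_i$ converge to
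\[
I_n=\int_{[0,1]^{n+1}}\sgn\sin\pi(x_0+\dots+x_n)\,dx .
\]
The Fourier series $\sgn\sin\pi s=\frac4\pi\sum_l\frac{\sin\pi ls}{l}$, taken
over odd $l\ge1$, converges boundedly. For such $l$ we have
$\int_0^1e^{i\pi lx}dx=\frac{2i}{\pi l}$. Hence
$I_n=2(-1)^{n/2}(2/\pi)^{n+2}\sum_l l^{-n-2}\neq0$.
\end{proof}

We also need the following standard fact from Lefschetz theory, see
\cite{DPS09}.

\begin{theo}
\label{thm-Lef}
Let $G$ be a proper holomorphic map from a complex manifold of dimension $n+1$
onto $\CM$, with isolated critical points. Up to homotopy, the manifold is
obtained from a regular fibre of $G$ by attaching cells of dimension $n+1$.
Each critical point contributes as many cells as its Milnor number.
\end{theo}

\subsection{Topological manifolds}

We write PL for piecewise linear. The following results are used as stated.

\begin{enumerate}[(T1)]
\item A compact polyhedron which is an integral homology manifold of dimension
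at least $5$, and in which every point has a simply connected link, is a
topological manifold (Cannon and Edwards, see \cite{Ed80}).

\item Every integral homology $3$-sphere bounds a compact contractible
topological $4$-manifold \cite{Fre82}.

\item A cell-like map between closed topological manifolds of the same
dimension, at least $5$, is a uniform limit of homeomorphisms \cite{Si72}. This
applies to a continuous surjection whose point preimages are compact
contractible manifolds.

\item Rational Pontryagin classes are defined for topological manifolds. They
extend the smooth ones, restrict to open subsets, are multiplicative for
products, and satisfy the signature theorem $\sign X=\langle\Ll(X),[X]\rangle$,
where $\Ll$ is the Hirzebruch class. For $m\ge2$ the Pontryagin numbers,
indexed by the partitions of $m$, are linear coordinates on the rational
bordism group of oriented topological $4m$-manifolds \cite{KS77,MS74}.

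\item If $X$ is a closed oriented topological manifold and
$x_1,\dots,x_j\in H^1(X;\ZM)$, then $\langle\Ll(X)\,x_1\cdots x_j,[X]\rangle$
is invariant under orientation preserving homotopy equivalences. This is the
Novikov conjecture for free abelian groups, proved by Novikov, Farrell--Hsiang,
Kasparov and Lusztig; see \cite{Ra95} for topological manifolds.

\item The signature of a closed oriented PL $4$-manifold with $w_2=0$ is
divisible by $16$. This is Rokhlin's theorem \cite{Ro52}, PL $4$-manifolds
being smoothable.
\end{enumerate}

\section{The toral automorphism associated with a cyclic covering}
\label{sec-cover}

Throughout the paper we set
\[
\Lambda=\{(a,b)\in\ZM^2 : a+b\equiv0 \bmod 3\},\qquad
E=\RM^2/\Lambda,\qquad B=\ZM^2/\Lambda .
\]
The torus $E$ is tiled by three unit squares, whose vertices form the subgroup
$B\cong\ZM/3$. We fix an integer $N\ge5$ and let $A$ be the hyperbolic
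automorphism of $E$ given by
\[
A=\begin{pmatrix}1&0\\3N&1\end{pmatrix}\begin{pmatrix}1&3N\\0&1\end{pmatrix}.
\]

\subsection{The covering}

Let $k\ge3$ be odd, and put $s_0=1$, $s_1=s_2=0$. We take unit squares $Q(t,i)$
with $t\in\ZM/3$ and $i\in\ZM/k$, and glue by translations
\begin{enumerate}
\item the right side of $Q(t,i)$ to the left side of $Q(t+1,i)$,
\item the top of $Q(t,i)$ to the bottom of $Q(t+1,\,i+s_t-s_{t+1})$.
\end{enumerate}
This gives a closed oriented surface $S=S_k$, which we equip with its flat path
metric. Let $\rho:S\to E$ send the point $(x,y)\in[0,1]^2$ of $Q(t,i)$ to
$(t+x,y)$. It is the quotient map by the automorphism $\kappa$ of order $k$
which takes $Q(t,i)$ to $Q(t,i+1)$.

\begin{lemma}
\label{lem-cover}
The map $\rho$ is a covering over $E\setminus B$. Every point of $B$ has a
single preimage, at which the local degree is $k$. In particular $S$ is
connected.
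\end{lemma}
\begin{proof}
Only the vertices need attention. Going once around the lower left corner of
$Q(t,i)$, that is, moving left, down, right and up, we arrive at
$Q(t,\,i+2s_{t-1}-s_{t-2}-s_t)$. The increment of $i$ is $2$ or $-1$, and both
generate $\ZM/k$.
\end{proof}

We say that $Q(t,i)$ lies in {\em row} $i$ and in {\em column} $j=i+s_t$. The
first gluing preserves the row and the second preserves the column. A row is
thus a cylinder with coordinates $(x,y)\in\RM/3\ZM\times[0,1]$, and a column is
a cylinder with coordinates $(x,y)\in[0,1]\times\RM/3\ZM$. In both cases the
square with first index $t$ corresponds to the interval $[t,t+1]$ of the
circular coordinate, and $\rho$ is given by $(x,y)$ modulo $\Lambda$.

Define
\[
\alpha(x,y)=(x+3Ny,\,y)\ \text{ on each row},\qquad
\beta(x,y)=(x,\,y+3Nx)\ \text{ on each column}.
\]
These maps are the identity on the boundaries of the respective cylinders, so
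they are homeomorphisms of $S$. The map $f=f_k=\beta\circ\alpha$ satisfies
\begin{equation}
\label{eq-lift}
\rho\circ f=A\circ\rho .
\end{equation}
It will be essential that $A$ does not depend on $k$.

\subsection{The linear model}

Let $(e_i)_{i\in\ZM/k}$ be the standard basis of $\RM^k$. We write $|v|$ for
the maximum norm of $v\in\RM^k$ and $\langle v\rangle$ for the sum of its
coordinates, and we let $H$ be the hyperplane $\langle v\rangle=0$. Set
\[
Pe_i=e_{i+1},\qquad C=2+P,\qquad C^T=2+P^{-1}.
\]
By the triangle inequality $|Cv|\ge|v|$ and $|C^Tv|\ge|v|$. Both matrices
multiply $\langle v\rangle$ by $3$. They are therefore invertible on $H$, with
inverses of norm at most $1$.

Let $\Gamma$ be the lattice of all $(\xi,\zeta)\in\ZM^k\times\ZM^k$ with
$\langle\xi\rangle+\langle\zeta\rangle\equiv0\bmod3$, and let
$T=\RM^{2k}/\Gamma$. The maps
\[
L_1(\xi,\zeta)=(\xi+NC\zeta,\ \zeta),\qquad
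L_2(\xi,\zeta)=(\xi,\ \zeta+NC^T\xi)
\]
and their inverses preserve $\Gamma$, so they are automorphisms of $T$.

\begin{lemma}
The automorphism $L=L_2L_1$ is hyperbolic.
\end{lemma}
\begin{proof}
An orbit $(\xi_m,\zeta_m)_{m\in\ZM}$ in $\RM^{2k}$ satisfies
$NC\zeta_m=\xi_{m+1}-\xi_m$ and $NC^T\xi_{m+1}=\zeta_{m+1}-\zeta_m$. If the
supremum $K$ of all $|\xi_m|$ and $|\zeta_m|$ is finite, then $NK\le2K$, and so
$K=0$.
\end{proof}

For $t\in\ZM/3$ let $\tau_t\in T$ be the common class of the integer vectors
whose coordinates add up to $t$ modulo $3$. We define $\Theta:S\to T$ on the
square $Q(t,i)$, which lies in column $j$, by
\[
\Theta(x,y)=\tau_t+(xe_j,\ ye_i),\qquad (x,y)\in[0,1]^2 .
\]
This respects both gluings, so $\Theta$ is Lipschitz. It is also injective.
Indeed, write a point of $S$ with $(x,y)\in[0,1)^2$. Its image determines $x$,
$y$ and $t$. It determines $j$ if $x\ne0$, and $i$ if $y\ne0$. Either index
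together with $t$ determines the square. If $x=y=0$, then $t$ determines the
point by Lemma~\ref{lem-cover}.

To compare the twists with $L_1$ and $L_2$, let $\phi$ be the $3$-periodic
function equal to $2x/3$ on $[0,1]$ and to $1-x/3$ on $[1,3]$. In cylinder
coordinates we have
\begin{align*}
\Theta(x,y)&=\bigl(\tfrac x3Ce_i+\phi(x)(e_{i+1}-e_i),\ ye_i\bigr)
&&\text{on row } i,\\
\Theta(x,y)&=\bigl(xe_j,\ \tfrac y3C^Te_j+\phi(y)(e_{j-1}-e_j)\bigr)
&&\text{on column } j.
\end{align*}
It follows that
\begin{equation}
\label{eq-almost}
\Theta\circ\alpha=L_1\circ\Theta+(\eps_1,0),\qquad
\Theta\circ\beta=L_2\circ\Theta+(0,\eps_2),
\end{equation}
where
\begin{align*}
\eps_1(x,y)&=\bigl(\phi(x+3Ny)-\phi(x)\bigr)(e_{i+1}-e_i)&&\text{on row } i,\\
\eps_2(x,y)&=\bigl(\phi(y+3Nx)-\phi(y)\bigr)(e_{j-1}-e_j)&&\text{on column } j.
\end{align*}
These expressions vanish on the boundaries of the cylinders. Hence $\eps_1$ and
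$\eps_2$ are Lipschitz maps $S\to H$. They satisfy $|\eps_l|\le2/3$ and
$\eps_l\circ\kappa=P\eps_l$.

\subsection{The embedding}

We now correct $\Theta$ so as to remove the error terms in \eqref{eq-almost}.

\begin{proposi}
\label{prop-embed}
There is a continuous injection $h:S\to T$ with $h\circ f=L\circ h$. If
$0<\theta<1$ and $2(3N+1)^\theta<N$, then $h$ is H\"older continuous of
exponent $\theta$.
\end{proposi}
\begin{proof}
Consider the following equations for continuous maps $u,\eta:S\to H$:
\begin{equation}
\label{eq-system}
NC\eta=\eps_1+u\circ\alpha-u\circ\beta^{-1},\qquad
NC^Tu=\eps_2+\eta\circ\beta-\eta\circ\alpha^{-1}.
\end{equation}
After inverting $NC$ and $NC^T$, this is a fixed point problem for a
contraction of ratio at most $2/N$ in the supremum norm. It has a unique
solution, whose norm $\delta$ satisfies $N\delta\le\frac23+2\delta$. Hence
$\delta\le2/9$. The maps $\alpha^{\pm1}$ and $\beta^{\pm1}$ are
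$(3N+1)$-Lipschitz. So if $2(3N+1)^\theta<N$, we also have a contraction in the
$\theta$-H\"older norm, and $u$ and $\eta$ are $\theta$-H\"older.

Set
\[
h=\Theta+(u\circ\beta^{-1},\ \eta),\qquad h'=\Theta+(u,\ \eta\circ\alpha^{-1}).
\]
Equations \eqref{eq-almost} and \eqref{eq-system} give
\begin{equation}
\label{eq-half}
h'\circ\alpha=L_1\circ h,\qquad h\circ\beta=L_2\circ h',
\end{equation}
and hence $h\circ f=L\circ h$.

It remains to prove injectivity. Let $R$ be the set of pairs $(p,q)$ with
$h(p)=h(q)$, and let $R'$ be the corresponding set for $h'$. By \eqref{eq-half},
$\alpha$ maps $R$ onto $R'$ and $\beta$ maps $R'$ onto $R$. Write
$\Delta g(p,q)=g(q)-g(p)$ and put
\[
K=\max\Bigl(\sup_R|\Delta\eta|,\ \sup_{R'}|\Delta u|\Bigr)\le\frac49<\frac12 .
\]
We claim that $K=0$.

The homomorphism $T\to E$ given by
$(\xi,\zeta)\mapsto(\langle\xi\rangle,\langle\zeta\rangle)$ takes $\Theta$ to
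$\rho$. Since $u$ and $\eta$ have values in $H$, it takes $h$ and $h'$ to
$\rho$ as well. So a pair of distinct points in $R$ or in $R'$ has the form
$(p,\kappa^ap)$ with $a\ne0$ in $\ZM/k$.

Let $(p,q)\in R$ be such a pair, with $p=(x,y)$ in row $i$. The second
component of the equation $h(p)=h(q)$ gives
$\Delta\eta(p,q)\equiv y(e_i-e_{i+a})$ modulo $\ZM^k$. As
$|\Delta\eta(p,q)|<1/2$, we conclude that
\[
\Delta\eta(p,q)=y'(1-P^a)e_i,\qquad |y'|=|\Delta\eta(p,q)|,
\]
for some $y'\equiv y\bmod1$. We subtract the first equation of
\eqref{eq-system} at $p$ from the same equation at $q$, and use
$\eps_1(q)=P^a\eps_1(p)$. With $v=Ny'Ce_i+\eps_1(p)$ this yields
\[
(1-P^a)v=\Delta u(\alpha p,\alpha q)-\Delta u(\beta^{-1}p,\beta^{-1}q).
\]
Both pairs on the right belong to $R'$, so $|(1-P^a)v|\le2K$.

The vector $v$ is supported on $\{i,i+1\}$ and $\langle v\rangle=3Ny'$. Hence
$|v|\ge\frac{3N}2|y'|$. Moreover $|(1-P^a)v|\ge|v|$. For $a\ne\pm1$ this holds
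because $v$ and $P^av$ have disjoint supports. For $a=1$ the coordinates of
$(1-P)v$ at $i$ and $i+2$ are $v_i$ and $-v_{i+1}$, because $k\ge3$. The case
$a=-1$ follows from $1-P^{-1}=-P^{-1}(1-P)$. Altogether
\[
|\Delta\eta(p,q)|\le\frac{4}{3N}K .
\]

Now let $(p,q)\in R'$ with $q=\kappa^ap\neq p$, and $p=(x,y)$ in column $j$. In
the same way we find $\Delta u(p,q)=x'(1-P^a)e_j$ with $|x'|=|\Delta u(p,q)|$.
The second equation of \eqref{eq-system} gives
\[
(1-P^a)v=\Delta\eta(\beta p,\beta q)-\Delta\eta(\alpha^{-1}p,\alpha^{-1}q),
\qquad v=Nx'C^Te_j+\eps_2(p).
\]
Here both pairs belong to $R$, the vector $v$ is supported on $\{j-1,j\}$, and
$\langle v\rangle=3Nx'$. So $|\Delta u(p,q)|\le\frac4{3N}K$.

Thus $K\le\frac4{3N}K$, which proves the claim. Consequently, if $(p,q)\in R$,
then $\eta$ and $u\circ\beta^{-1}$ take the same values at $p$ and $q$. It
follows that $\Theta(p)=\Theta(q)$, and so $p=q$.
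\end{proof}

\section{Fibres of the sum map}
\label{sec-fibres}

We now combine coverings of different degrees. Since they all lift the same
automorphism $A$, a linear relation in $E$ cuts out an invariant subset of
their product.

\subsection{Preliminaries}

Let $n\ge2$ and let $\kk=(k_0,\dots,k_n)$ consist of odd integers $k_i\ge3$.
Write $\rho_i:S_{k_i}\to E$ for the coverings, and set
\[
Z=S_{k_0}\times\dots\times S_{k_n},\qquad
\ff=f_{k_0}\times\dots\times f_{k_n},\qquad
F(p_0,\dots,p_n)=\sum_i\rho_i(p_i)\in E .
\]
The system $(Z,\ff)$ is toral by Proposition~\ref{prop-embed}, and
$F\circ\ff=A\circ F$ by \eqref{eq-lift}. The point $c=(1/N,0)$ of $E$ does not
lie in $B$. It is fixed by $A$, since $Ac-c=(0,3)\in\Lambda$. We define
\[
M(\kk)=F^{-1}(c),\qquad Y(\kk)=F^{-1}(0).
\]
Both sets are preserved by $\ff$, so {\em both carry toral systems}.

Identify $\RM^2$ with $\CM$ and give $S_{k_i}$ the complex structure for which
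$\rho_i$ is holomorphic. Then $F$ is holomorphic, and its critical points are
the points all of whose coordinates are vertices. Near such a point $p$,
Lemma~\ref{lem-cover} provides holomorphic coordinates in which
\[
F=F(p)+z_0^{k_0}+\dots+z_n^{k_n}.
\]
The set of critical values is $B$, and there are $3^n$ critical points over
each of its elements. In particular $M(\kk)$ is a closed smooth manifold of
real dimension $2n$.

\begin{lemma}
\label{lem-fibre}
Every fibre of $F$ is connected, and its smooth part is stably parallelizable.
\end{lemma}
\begin{proof}
The deck group $\ZM/k_0$ of $\rho_0$ acts on the fibre. The quotient is
$S_{k_1}\times\dots\times S_{k_n}$, which is connected, and the quotient map is
open and closed. So every non-empty open and closed subset of the fibre meets
every orbit. The action has a fixed point, namely any point of the fibre for
which $p_0$ is a vertex. Hence the fibre is connected.

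Closed oriented surfaces are stably parallelizable, and so is $Z$. The smooth
part of a fibre has trivial normal bundle in $Z$, which gives the second
statement.
\end{proof}

\subsection{The regular fibre}

The following argument is that of \cite{DPS09}.

\begin{theo}
\label{thm-asph}
The connected invariant $2n$-manifold $M=M(\kk)$ has $\pi_n(M)\ne0$, and the
group $H_{n+1}(\pi_1(M);\ZM)$ has infinite rank. Consequently, for $d=4$ and
for every $d\ge6$ there is a connected invariant $d$-manifold which is not
aspherical, and whose fundamental group is not that of any finite aspherical
complex.
\end{theo}
\begin{proof}
Let $\widetilde Z\to Z$ be the pullback under $F$ of the covering $\CM\to E$.
The induced map $\widetilde Z\to\CM$ is proper and holomorphic. It has
infinitely many critical points, all isolated, and $M$ is a regular fibre. By
Theorem~\ref{thm-Lef}, $\widetilde Z$ is obtained up to homotopy from $M$ by
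attaching infinitely many cells of dimension $n+1\ge3$. Hence $\widetilde Z$ is
connected and $\pi_1(M)=\pi_1(\widetilde Z)$. Moreover the pair
$(\widetilde Z,M)$ is $n$-connected, and $H_{n+1}(\widetilde Z,M)$ has infinite
rank.

The space $\widetilde Z$ covers a product of surfaces of positive genus, so it
is aspherical. Therefore $\pi_n(M)\cong\pi_{n+1}(\widetilde Z,M)$. By the
Hurewicz theorem this group surjects onto $H_{n+1}(\widetilde Z,M)$, so it is
not zero. In the exact sequence
\[
H_{n+1}(\widetilde Z)\longrightarrow H_{n+1}(\widetilde Z,M)
\longrightarrow H_n(M)
\]
the last group is finitely generated. So the first, which is
$H_{n+1}(\pi_1(M))$, has infinite rank.

For the last statement take $n=2$, and multiply by $\TM^{d-4}$ if $d\ge6$. The
groups $\pi_2$ and $H_3(\pi_1)$ of the product contain those of $M$ as direct
summands.
\end{proof}

\subsection{The singular fibre}

From now on the $k_i$ are also pairwise coprime. Let $Y^\circ$ be obtained from
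$Y=Y(\kk)$ by removing small open balls around the $3^n$ critical points. It is
a compact smooth manifold, oriented by its complex structure. Each of its
boundary components is the homology sphere $\Sigma(\kk)$, and $Y$ is recovered
by attaching a cone to each of them. Hence $Y$ is a polyhedron and an integral
homology manifold.

If $n\ge3$, the cones are discs by Theorem~\ref{thm-Br}(ii). Then $Y$ is a
closed topological manifold, and we set $\widehat Y=Y$.

If $n=2$, we use (T2) to attach to each boundary component of $Y^\circ$ a
collar, followed by a compact contractible manifold. We call the resulting
closed topological $4$-manifold $\widehat Y$. Collapsing each contractible
piece to a point defines a map $\widehat Y\to Y$. We do not claim that
$\widehat Y$ is invariant in this case. The next lemma shows that the
difference between the two spaces disappears in products.

\begin{lemma}
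\label{lem-product}
Let $X$ be a product of at least two factors. Suppose that one factor is a
space $Y(\kk)$, and that each of the others is such a space or a torus of
dimension at least $2$. Then $X$ is a connected invariant manifold. It is
homeomorphic to the product $\widehat X$ in which every $Y(\kk)$ is replaced by
$\widehat Y(\kk)$.
\end{lemma}
\begin{proof}
The space $X$ is connected and carries a toral system. It is a polyhedron and
an integral homology manifold of dimension at least $6$. The link of a point of
$X$ is the join of the links of its coordinates. These are connected and there
are at least two of them, so the join is simply connected. By (T1), $X$ is a
topological manifold. The point preimages of the natural map $\widehat X\to X$
are compact contractible manifolds, so (T3) applies.
\end{proof}

\begin{lemma}
\label{lem-char}
The Stiefel--Whitney classes and the rational Pontryagin classes of
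$\widehat Y$ vanish in all degrees strictly between $0$ and $2n$. If $n$ is
even, then
\[
\sign\widehat Y(\kk)=-3^n\sigma(\kk).
\]
\end{lemma}
\begin{proof}
In both cases $\widehat Y$ is the union of $Y^\circ$ and of compact
contractible $2n$-manifolds $W$. For $j<2n$ and any coefficients, duality gives
$H^j(W,\partial W)\cong H_{2n-j}(W)=0$. So the restriction from $\widehat Y$ to
the interior of $Y^\circ$ is injective on $H^j$. The first statement now
follows from Lemma~\ref{lem-fibre}.

Let $M'$ be a regular fibre of $F$ close to $Y$. By Ehresmann's theorem, its
part outside the balls is diffeomorphic to $Y^\circ$, preserving orientations.
Its part inside each ball is a Milnor fibre. Since $M'$ is stably
parallelizable, its signature vanishes. Additivity of the signature gives
\[
0=\sign Y^\circ+3^n\sigma(\kk).
\]
The contractible pieces contribute nothing, so $\sign\widehat Y=\sign Y^\circ$.
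\end{proof}

\subsection{An example: the exponents $3$, $5$ and $13$}
\label{ssec-example}

We evaluate \eqref{eq-sigma} for $\kk=(3,5,13)$. There are $2\cdot4\cdot12=96$
terms, corresponding to the numbers
\[
s=\frac l{15}+\frac j{13},\qquad
l\in\{8,11,13,14,16,17,19,22\},\quad 1\le j\le12 .
\]
They lie in $(0,3)$, and none is an integer. The condition $s<1$ holds for $6$,
$3$ and $1$ values of $j$ when $l=8$, $11$ and $13$ respectively, and never
otherwise. So ten terms have $s<1$. By the symmetry $s\mapsto3-s$, ten terms
have $s>2$. The remaining $76$ have $1<s<2$. Hence
$\sigma(3,5,13)=20-76=-56$, and Lemma~\ref{lem-char} gives
\begin{equation}
\label{eq-504}
\sign\widehat Y(3,5,13)=504\equiv8\bmod16,\qquad
w_2\bigl(\widehat Y(3,5,13)\bigr)=0 .
\end{equation}

\paragraph{Main result}
These two properties conflict with Rokhlin's theorem, and the conflict persists
after multiplication by a torus.

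\begin{theo}
\label{thm-PL}
For every $j\ge2$ the space $X=Y(3,5,13)\times\TM^j$ is a connected invariant
manifold of dimension $4+j$. It is not homotopy equivalent to any closed PL
manifold.
\end{theo}
\begin{proof}
By Lemma~\ref{lem-product}, $X$ is a connected invariant manifold homeomorphic
to $\widehat X=\widehat Y\times\TM^j$. Let $x\in H^j(\widehat X;\ZM)$ be the
pullback of the orientation class of $\TM^j$. It is a product of classes of
degree one. By (T4) and \eqref{eq-504},
\[
\langle\Ll(\widehat X)\,x,[\widehat X]\rangle=504,\qquad
w_1(\widehat X)=w_2(\widehat X)=0 .
\]

Suppose that $g:X'\to\widehat X$ is a homotopy equivalence from a closed PL
manifold. Stiefel--Whitney classes of closed manifolds are homotopy invariants,
by Wu's formula. So $w_1(X')=w_2(X')=0$. We orient $X'$ so that $g$ has degree
one.

Make the composition $X'\to\widehat X\to\TM^j$ simplicial by a homotopy, and
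let $V$ be the preimage of an interior point of a $j$-simplex. Then $V$ is a
closed oriented PL $4$-manifold with a neighbourhood $V\times\RM^j$ in $X'$,
and it is Poincar\'e dual to $g^*x$. Its characteristic classes are the
restrictions of those of $X'$. Hence $w_2(V)=0$, and by (T5)
\[
\sign V=\langle\Ll(X')\,g^*x,[X']\rangle=504 .
\]
This contradicts (T6).
\end{proof}

\subsection{Pontryagin numbers}

Let $Y_1=Y(3,5,13)$. For $m\ge2$ let $Y_m=Y(\kk)$, where $\kk$ consists of
$2m+1$ distinct odd primes, so large that $\sigma(\kk)\ne0$. Such primes exist
by Lemma~\ref{lem-nonzero}. The space $Y_m$ has dimension $4m$. For a partition
$I=(i_1,\dots,i_r)$ we write $Y_I=Y_{i_1}\times\dots\times Y_{i_r}$.

\begin{theo}
\label{thm-bord}
Let $m\ge2$. As $I$ runs through the partitions of $m$, the spaces $Y_I$ are
connected oriented invariant $4m$-manifolds of non-zero signature. They form a
basis of the rational bordism group of oriented topological $4m$-manifolds.
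\end{theo}
\begin{proof}
If $I=(m)$, then $Y_I$ is a manifold because $2m\ge3$. Otherwise
Lemma~\ref{lem-product} applies. In both cases $Y_I$ is a connected invariant
manifold homeomorphic to $\widehat Y_{i_1}\times\dots\times\widehat Y_{i_r}$.
Its signature is the product of the signatures of these factors, and they are
non-zero by Lemma~\ref{lem-char}.

By the same lemma, the total rational Pontryagin class of $\widehat Y_i$ is
$1+b_i\omega_i$, where $\omega_i$ is the orientation class and $b_i\in\QM$. The
signature theorem shows that $b_i\ne0$. The total Pontryagin class of $Y_I$ is
therefore
\[
(1+b_{i_1}\omega_{i_1})\times\dots\times(1+b_{i_r}\omega_{i_r}).
\]
Let $J=(j_1,\dots,j_s)$ be a partition of $m$. The Pontryagin number
$p_{j_1}\cdots p_{j_s}[Y_I]$ equals $b_{i_1}\cdots b_{i_r}$ times the number of
ways to distribute the $r$ parts of $I$ into $s$ labelled groups with sums
$j_1,\dots,j_s$. It vanishes unless $I$ refines $J$, and it is non-zero if
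$I=J$. For an ordering of the partitions compatible with refinement, the matrix
of Pontryagin numbers is thus triangular and invertible. We conclude by (T4).
\end{proof}

\begin{rem}{\em
A product of $2m$ surfaces $S_k$ has vanishing Pontryagin numbers and Euler
characteristic $(3-3k)^{2m}\ne0$. So for $m\geq2$, no non-trivial linear
combination of the Pontryagin numbers and the Euler characteristic vanishes on
all connected oriented invariant $4m$-manifolds.}
\end{rem}

\subsection{Regularity and mixing}

We finish by describing the size of the invariant sets and the dynamics on
them. The homeomorphism types constructed above do not depend on $N$. For
$Y(\kk)$ this is clear, and for $M(\kk)$ it holds because all regular fibres of
$F$ are diffeomorphic. We are therefore free to take $N$ large.

\begin{proposi}
\label{prop-reg}
Let $X$ be one of the $d$-manifolds constructed in Theorems~\ref{thm-asph},
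\ref{thm-PL} and~\ref{thm-bord}, and let $\epsilon>0$. Then $X$ is homeomorphic
to an invariant set of a hyperbolic toral automorphism which has Hausdorff
dimension less than $d+\epsilon$, and on which the automorphism is
topologically mixing.
\end{proposi}
\begin{proof}
On each product of squares, $F$ is the restriction of an affine submersion. So
$X$, as a subset of a product of flat surfaces and tori, is a finite union of
Euclidean polytopes of dimension at most $d$. Given $\theta<1$,
Proposition~\ref{prop-embed} makes the embedding of $X$ $\theta$-H\"older once
$N$ is large. Its image then has Hausdorff dimension at most $d/\theta$.

Mixing passes to products, so for the second statement it suffices to treat a
fibre $X=M(\kk)$ or $X=Y(\kk)$. We use the Hopf argument. Let $U\subset X$ be
the invariant set of points none of whose coordinates is a vertex. The smooth
part of $X$ is connected, since $X$ and the links are connected. The set $U$ is
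the complement in it of a proper analytic subset, so $U$ is open, dense and
connected.

The maps $\rho_i$ identify $U$ locally with
$\{z\in(\RM^2)^{n+1}:\sum z_i=0\}$. In these charts $\ff$ is affine, with
linear part $A\times\dots\times A$. It therefore preserves Lebesgue measure on
$U$, which is finite and has full support in $X$. Two points of a small convex
chart which differ by a stable vector of the linear part are forward
asymptotic. Two which differ by an unstable vector are backward asymptotic.

Let $g\in L^2(X)$. By \cite{Co07}, every weak limit point of the sequence
$(g\circ\ff^l)_{l\geq 0}$ is, off a null set, constant on forward asymptotic
classes and on backward asymptotic classes. By Fubini's theorem it is almost
everywhere constant in each small product chart, hence on the connected set
$U$. So $\ff$ is mixing for a measure of full support, and therefore
topologically mixing.
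\end{proof}

\end{document}
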